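# Every pure braid is realized in the planar N-body problem, for an open set of masses

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $N\ge3$ we find an open set of masses for which every pure braid on $N$ strands is realized by a collision-free periodic solution of the planar Newtonian $N$-body problem. For the same masses, every pure braid modulo full twists is realized by a relative periodic solution with zero angular momentum.

## 1. Introduction

Consider the planar $N$-body problem
$$\ddot q_i=\sum_{k\ne i}m_k\frac{q_k-q_i}{|q_k-q_i|^3},\qquad q_0,\dots,q_{N-1}\in\mathbb C,$$
with fixed center of mass and angular momentum $J$. A collision-free periodic solution determines a conjugacy class in the pure braid group $P_N$.

Let $\mathcal X_N$ be the space of collision-free configurations modulo translations, rotations and scalings, and put $\Pi_N=\pi_1(\mathcal X_N)$. A configuration is determined by $q_1-q_0\in\mathbb C^*$ and its shape. Hence $P_N=\mathbb Z\times\Pi_N$, where the first factor is the center.

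A *relative periodic* solution is one that is periodic modulo rotations. It determines a conjugacy class in $\Pi_N$. Its *rotation angle* is the increment of $\arg(q_1-q_0)$ over a period.

"Is every braid realized?" is the third of Montgomery's four open questions on the $N$-body problem [12]; see also Moore [13]. Hsiang asked it for three bodies in 1996, and the case $J=0$ has been pursued since then [11].

The best previous result is due to Moeckel and Montgomery [9]. For **three** equal or nearly equal masses and small **nonzero** $J$, every class of $\Pi_3$ is realized by a **relative** periodic solution. They leave $J=0$ open. For $N\ge4$ only particular families of braids have been realized; see [6, 7, 14]. Variational methods give most classes for strong-force potentials [10], but Newtonian minimizers can have collisions.

**Theorem.** *Let $N\ge3$, and let $\mu>0$ be sufficiently small. For every vector of positive masses sufficiently close to $(1,\mu,\mu,0,\dots,0)$ there is $J_0>0$ such that the following holds at energy $-1$.*

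**(a)** *For every $|J|\le J_0$, and in particular for $J=0$, every conjugacy class of $\Pi_N$ is realized by infinitely many hyperbolic relative periodic solutions with angular momentum $J$.*

**(b)** *Every conjugacy class of $P_N$ is realized by infinitely many solutions that are periodic in the inertial frame. Their angular momenta can be taken arbitrarily small.*

*The classes are realized over minimal periods. Along all these solutions, all mutual distances stay in one compact subinterval of $(0,\infty)$.*

The masses do not depend on the braid. Three things are new: the number of bodies is arbitrary, zero angular momentum is included, and all of $P_N$ is realized by truly periodic solutions. The last two are new even for $N=3$. We make no claim about equal or arbitrary masses.

**Method.** Yu [15] constructs collinear solutions with regularizable collisions, and suggests using such solutions to understand the global dynamics. Our key ingredient is a regularized collinear arc on which the bodies come to rest. Nearby collision-free solutions can turn around and retrace their path. This makes the braids that we realize a group, so it suffices to realize generators. Cancellation of a different kind is also essential in [9].

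We call body $0$ the *Sun*, bodies $1,2$ the *planets*, and the others *asteroids*. Our solutions are of Poincaré's second species: they follow Kepler arcs joined by close encounters. The use of Levi-Civita variables to shadow such chains follows Bolotin–MacKay [2] and Bolotin–Negrini [3, 4]; we prove the version we need. The treatment of the asteroids is an anti-integrable limit in the sense of [1].

## 2. Reduction to a homoclinic statement

The *reduced flow* is the flow at fixed energy and angular momentum, modulo rotations. A *brake orbit* has an instant at which all velocities vanish. A periodic brake orbit retraces its path, so it is contractible in $\mathcal X_N$. An orbit homoclinic to it therefore has a well-defined class in $\Pi_N$.

The term "collision-free" always excludes collisions between massless bodies too.

**Proposition 1.** *For small $\mu>0$ and masses $(1,\mu,\mu,0,\dots,0)$, there is a negative energy at which the reduced flow with $J=0$ has the following properties.*

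1. *There is a collision-free hyperbolic periodic brake orbit $O$.*
2. *There are finitely many collision-free transverse homoclinic orbits to $O$ whose classes generate $\Pi_N$.*
3. *The rotation angle $\rho(J)$ of the continuation of $O$ satisfies $\rho'(0)\ne0$.*

**Proof of the Theorem.** Rescale the energy to $-1$. Add the time reversals of the homoclinic orbits, which have the inverse classes. Every $g\in\Pi_N$ is now a nonempty positive word in finitely many homoclinic classes.

In position and velocity coordinates, the reduced flow near these orbits depends smoothly on $J$ and on the masses, including zero asteroid masses. So $O$ and the transverse homoclinic orbits persist for nearby masses and $|J|\le J_0$. At $J=0$ the continuation of $O$ is invariant under time reversal, by uniqueness. Thus $\rho(0)=0$, and we may assume that $\rho$ is strictly monotone on $[-J_0,J_0]$.

We use the Smale–Birkhoff theorem and the structural stability of hyperbolic sets [8]. They give a hyperbolic periodic orbit shadowing any cyclic sequence of these homoclinic orbits, separated by sufficiently many circuits of $O$. This orbit lies in a fixed compact collision-free set and depends continuously on $J$.

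Apply this to a word for $g$, and let one of the stays near $O$ consist of $n$ circuits. For large $n$ the period is minimal, since that long stay occurs only once. This proves (a).

The rotation angle of this orbit is continuous in $J$ and equals $n\rho(J)+o(n)$. Fix $k\in\mathbb Z$ and $0<J_1\le J_0$. For every large $n$, the angle equals $2\pi k$ at some $|J|<J_1$. The corresponding solution is periodic and realizes $(k,g)\in P_N$. This proves (b). ∎

The rest of the paper proves Proposition 1.

## 3. Collision chains of two Kepler planets

Write $u\wedge v=\operatorname{Im}(\bar uv)$. At $\mu=0$ the Sun is at the origin and each planet obeys $\ddot q=-q/|q|^3$. Collisions with the Sun are regularized. The period at energy $h<0$ is $T(h)=2\pi(-2h)^{-3/2}$.

An orbit starting at $r>0$, with radial velocity $v$ and angular momentum $G\ne0$, has polar equation
$$\frac1{|q|}=\frac{1-\cos\vartheta}{G^2}+\frac{\cos\vartheta}{r}-\frac vG\sin\vartheta. \tag{1}$$
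At $\vartheta=\pm\pi$ its radial velocity is $-v$, and its radius $r'$ satisfies $1/r+1/r'=2/G^2$.

For a nearly radial arc with initial and final radial velocities $v,v'$, conservation of $q/|q|+iG\dot q$ gives the change of polar angle:
$$\vartheta=(v-v')G+o(G)\pmod{2\pi}. \tag{2}$$

Fix the sum $E=h_1+h_2$ of the planets' energies, and let $G_1+G_2=0$. At a collision of the planets, rotate the collision point to $r>0$. The velocities are then
$$\dot q_1=V-We^{i\theta},\qquad \dot q_2=V+We^{i\theta},\qquad V^2+W^2-2/r=E,$$
with $V$ real and $W>0$. We call $(r,V)$ the *state* and $\theta$ the *direction*. Time reversal acts on states by $\iota(r,V)=(r,-V)$.

A *move* is a motion from one collision of the planets to the next. Put $z=q_2-q_1$. A move is *transverse* if $\dot z\wedge\partial_\theta z\ne0$ at arrival, where $\theta$ is the departure direction. By the implicit function theorem, a transverse move continues to nearby initial states and defines a local *state map*.

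### 3.1 The brake moves

Take $\theta=0$, with planet 2 moving outward and planet 1 inward. Planet 1 bounces off the Sun before reaching its apocenter. The times to apocenter are
$$\tau_1=\frac{T(h_1)}2+\int_0^r\frac{dx}{\sqrt{2h_1+2/x}},\qquad \tau_2=\frac{T(h_2)}2-\int_0^r\frac{dx}{\sqrt{2h_2+2/x}}. \tag{3}$$
Set $r=W=1$. Then $\tau_2<\tau_1$ at $V=0$, while $\tau_2-\tau_1\to\infty$ as $V\uparrow\sqrt2-1$. Choose $V_*\in(0,\sqrt2-1)$ with $\tau_1=\tau_2$, and fix
$$E=V_*^2-1,\qquad p=(1,V_*),\qquad \bar p=(1,-V_*).$$

Starting from $p$, the planets come to rest simultaneously, retrace their paths, and collide in state $\bar p$ with direction $\pi$. They do not meet earlier. Indeed, after the rest time their distance increases until planet 1 hits the Sun. From then until arrival, $q_1<1<q_2$.

Call this move $B_0$. Exchanging the planets gives a move $B_\pi$ with the same state map $B$. By (2), at arrival
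$$\partial_\theta\arg(q_2/q_1)=2(V_*+1)+2(V_*-1)\ne0,$$
so both moves are transverse. Let $R=2/(2-(1+V_*)^2)$ be the radius at which the outer planet rests.

### 3.2 The symmetric moves

Start at $\bar p$ with $\theta=\pm\pi/2$. The planets follow mirror-image arcs with $|G|=1$. They collide after half a turn, in state $p$ and with direction $\pm\pi/2$. Call these moves $S_\pm$.

For nearby states, $1/r$ and $1/r'$ are the roots of $G^2u^2-2u+V^2-E=0$. So both moves have the state map
$$S(r,V)=\Big(\frac2{V^2-E}-r,\,-V\Big).$$

To check transversality, suppose that for nearby $\theta$ the planets pass through a common point at times $t_1(\theta),t_2(\theta)$. Differentiation gives
$$\dot z\wedge\partial_\theta z=(\dot q_1\wedge\dot q_2)\,\partial_\theta(t_2-t_1). \tag{4}$$
Here the common point is at $\vartheta=\pm\pi$, and $\dot q_1\wedge\dot q_2\ne0$ since $V_*\ne0$.

By (1), the half-turn time $\int|q|^2\,d\vartheta/G$ has positive derivative in $v$. At $\theta=\pm\pi/2$ the value of $|G|$ is stationary, and the two radial velocities vary in opposite directions. Hence (4) is nonzero.

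### 3.3 The free moves

**Lemma 2.** *For a dense set of $\theta\in(0,\pi/2)$ there are transverse moves from $p$ to $p$ and from $\bar p$ to $\bar p$ that depart and arrive with direction $\theta$. Their state maps are the identity.*

*Proof.* By time reversal and exchange of the planets, it suffices to treat $p$. Put $c=\cos\theta$. The radial velocities and semimajor axes satisfy
$$v_{1,2}=V_*\mp c,\qquad 1/a_{1,2}=1-V_*^2\pm2V_*c.$$
The period ratio $u=T_1/T_2$ has nonzero derivative in $c$.

If $u=k/l$ in lowest terms, both planets return to their initial positions and velocities at time $lT_1=kT_2$. This return is transverse by (4). For nearby states we keep $h_1,h_2$ fixed by adjusting $\theta$, so the state map is the identity.

We must exclude an earlier collision. By (1), the ellipses have only one other common point, at $\vartheta=\pm\pi$. Kepler's equation gives the first passage times there:
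$$t_i=a_i^{3/2}\big(\pi+2\arctan(v_i\sqrt{a_i})\big)+\frac{2a_iv_i}{1+c^2}. \tag{5}$$
Put $f(u)=(t_1-t_2)/T_2$. An earlier collision implies $lf(k/l)\in\mathbb Z$.

Suppose this holds for all reduced fractions in some interval. Given such a fraction $k/l$, choose $k',l'$ with $k'l-kl'=1$. For large $n$, the difference quotient of $f$ between $k/l$ and $(nk+k')/(nl+l')$ is an integer. So $f'(k/l)\in\mathbb Z$, and by continuity $f'$ is constant. Thus $t_1-t_2=\alpha T_1+\beta T_2$ for some constants $\alpha,\beta$.

By (5), this identity extends analytically to $|c|<(1-V_*^2)/(2V_*)$. At each end of that interval one $T_i$ tends to infinity with $t_i/T_i\to1$, while the other stays bounded. Hence $\alpha=1$ and $\beta=-1$, that is, $T_1-t_1=T_2-t_2$.

But $T_i-t_i$ is the time of the second half-turn, which by (1) is strictly decreasing in $v_i$. This is a contradiction for $0<c<1$. ∎

Fix four such directions $\theta_1<\theta_2<\theta_3<\theta_4$. The resulting eight moves are the *free moves*. During all our moves the planets stay in $|q|\le R$.

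### 3.4 Hyperbolicity and twist

**Lemma 3.** *The fixed point $p$ of $S\circ B$ is hyperbolic.*

*Proof.* Write $S\circ B=(S\iota)\circ(\iota B)$. Put $D=(h_2-h_1)/2=VW$ and $\Delta=\tau_2-\tau_1$. The map $\iota B$ preserves $D$ and changes the sign of $\Delta$. At $p$,
$$dD=(1-V_*^2)\,dV-V_*\,dr,\qquad d\Delta=k_1\,dD-k_2\,dr.$$
By (3), $k_2>0$ and
$$k_1\ge\tfrac12T'(h_2)-\int_0^1(2h_1+2/x)^{-3/2}dx\ge3\pi-(1-V_*)^{-3}>0.$$
So $d(\iota B)$ has eigenvalues $-1$ and $+1$, on lines whose slopes $dV/dr$ are respectively
$$s_-=\frac{V_*}{1-V_*^2}>0,\qquad s_+=\frac{V_*+k_2/k_1}{1-V_*^2}>s_-.$$
In the coordinates $(r,V)$, therefore,
$$d(S\circ B)=\begin{pmatrix}-1&-4V_*\\0&1\end{pmatrix}\frac1{s_+-s_-}\begin{pmatrix}-s_+-s_-&2\\-2s_+s_-&s_++s_-\end{pmatrix}.$$
The determinant is $1$, and the trace is $\big(2(s_++s_-)+8V_*s_+s_-\big)/(s_+-s_-)>2$. ∎

Transverse moves also continue to small $j=G_1+G_2$. The state then consists of $r$ and the mean radial velocity. Let $\rho_B$ and $\rho_S$ be the angles from the departure point to the arrival point. At $j=0$ they equal $0$ and $\pi$, for all nearby states.

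For $B$, formula (2) gives $\rho_B=2(V_*-1)G_1=2(V_*+1)G_2$ to first order. For $S$, formula (1) shows that $2/G_i^2-V_*(\rho_S-\pi)/G_i$ is independent of $i$ to first order. Hence
$$\partial_j\rho_B=-\frac{1-V_*^2}{V_*}<0,\qquad \partial_j\rho_S=-\frac2{V_*}<0. \tag{6}$$

### 3.5 Itineraries

An *itinerary* is a bi-infinite sequence of our moves with two properties at each junction. The states agree, and the arrival direction $\theta^-$ and next departure direction $\theta^+$ satisfy $\theta^+\not\equiv\theta^-\pmod\pi$.

The *deflection* $\delta$ is the representative of $\theta^+-\theta^-$ in $(-\pi,\pi)$. The *sweep* is
$$\chi=\delta+\pi\operatorname{sgn}\delta. \tag{7}$$
This is the polar angle swept by an attractive Kepler hyperbola with deflection $\delta$.

We impose a bound on the number of consecutive free moves. The bound is arbitrary but is fixed before $\mu$ is chosen.

## 4. Shadowing

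**Lemma 4.** *Consider the system*
$$\ddot z=-\kappa z/|z|^3+f(z,Y,\kappa),\qquad \dot Y=F(z,Y,\kappa),$$
*with $f,F$ smooth. Let $|w^-|=|w^+|\neq0$ and $w^+\ne\pm w^-$. Start with $Y(0)=Y_0$, and with $(z,\dot z)(0)$ at the pericenter of the Kepler hyperbola with incoming and outgoing asymptotic velocities $w^-,w^+$.*

*There is $t_0>0$ such that, for $0<\pm t\le t_0$, the solution converges as $\kappa\downarrow0$ to the solution of the $\kappa=0$ system with initial data $(z,\dot z,Y)=(0,w^\pm,Y_0)$. The convergence is locally uniform and $C^1$ in $(t,w^-,w^+,Y_0)$. Moreover $|z(t)|\asymp\kappa+|t|$ on $[-t_0,t_0]$, and the increment of $\arg z$ on this interval is $\chi+O(t_0)+o(1)$.*

*Proof.* Put
$$z=\xi^2,\qquad 2\lambda^2=\tfrac12|\dot z|^2-\kappa/|z|,\qquad dt=|\xi|^2ds/\lambda,\qquad \eta=d\xi/ds.$$
With primes denoting $d/ds$, the equations become
$$\eta'=\xi+\frac{f|\xi|^2\bar\xi}{2\lambda^2}-\frac{\lambda'}\lambda\eta,\qquad \lambda'=\frac{\operatorname{Re}(\bar f\xi\eta)}{2\lambda}.$$
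Set $a=(\xi+\eta)/2$, $b=(\xi-\eta)/2$ and $U=(Y,\lambda,t)$. Then
$$a'=a+O_3,\qquad b'=-b+O_3,\qquad U'=O_2,$$
where $O_k$ is smooth and vanishes to order $k$ at $a=b=0$.

Let $\varepsilon=\sqrt\kappa$. By scaling, $(a,b)(0)=\varepsilon(\alpha_0,\beta_0)$, where $\alpha_0,\beta_0$ are smooth functions of $w^\pm$ alone and $2\lambda(0)\alpha_0/\bar\alpha_0=w^+$. Substitute $\sigma=\varepsilon e^s$ and $(a,b)=\sigma(\alpha,\beta)$. For $\sigma\ge\varepsilon$ we obtain
$$\alpha=\alpha_0+\int_\varepsilon^\sigma uF_1\,du,\qquad \beta=\frac{\varepsilon^2}{\sigma^2}\beta_0+\frac1{\sigma^2}\int_\varepsilon^\sigma u^3F_2\,du,\qquad U=U_0+\int_\varepsilon^\sigma uF_3\,du,$$
with each $F_i$ smooth in $(u,\alpha,\beta,U,\kappa)$.

On $[\varepsilon,\sigma_0]$, with $\sigma_0$ small and fixed, this is a uniform contraction. The factor $\varepsilon^2/\sigma^2$ is bounded and tends to zero in $L^1$. Gronwall's inequality now shows that the solution and its first derivatives in the data converge, for $\sigma>0$, to those of the equations with $\varepsilon=0$.

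In the limit solution, $z\to0$ and $\dot z=2\lambda\eta/\bar\xi\to w^+$ as $\sigma\to0$. This identifies it with the stated solution.

Finally, $\alpha+\beta=\alpha_0+(\varepsilon/\sigma)^2\beta_0+O(\sigma^2)$. The leading term describes the exact hyperbola and is bounded away from zero. So $|z|\asymp\sigma^2$ and $dt/d\sigma\asymp\sigma$. We can therefore return to the variable $t$, and the remaining claims follow. Negative times are treated by reversal. ∎

Now take masses $(1,\mu,\mu)$, energy $\mu E$ and angular momentum $\mu j$. Put $Q=(q_1+q_2)/2-q_0$. At a closest approach of the planets, rotate so that $Q>0$. Record the *data*
$$x=(c,\theta^-,\theta^+),\qquad c=(Q,\operatorname{Re}\dot Q),$$
where $\theta^\pm$ are the asymptotic directions of the osculating hyperbola of $z$. Here $\kappa=2\mu$.

At pericenter, $z$ and $z\wedge\dot z$ are $\mu$ times smooth functions of $w^\pm$. The two conservation laws therefore determine $|w^\pm|$ and $\operatorname{Im}\dot Q$ smoothly, down to $\mu=0$. For $\mu>0$, the data are coordinates on a Poincaré section of the reduced flow.

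Collisions of a planet with the Sun are regularized by Levi-Civita's transformation. This regularized flow is smooth in $\mu\ge0$.

**Proposition 5.** *For $j=0$ and all small $\mu>0$, every itinerary is followed by a regularized reduced orbit. It is the only one with data in a fixed small neighborhood of the limiting data, and its data converge uniformly as $\mu\to0$. The orbit depends continuously on the itinerary in the product topology. The linearized Poincaré maps along it have no nonzero bounded orbit.*

*Proof.* Choose a section in the interior of the $k$th move. Flow the data $x_k$ forward and $x_{k+1}$ backward to it. Equating the results gives four equations
$$\Phi^\mu_k(x_k,x_{k+1},j)=0.$$
By Lemma 4, $\Phi_k^\mu\to\Phi_k^0$ in $C^1$. The convergence is uniform in $k$, because there are only finitely many types of equations.

The limit $\Phi^0_k$ does not involve $\theta_k^-$ or $\theta_{k+1}^+$. Transversality of the move says that its derivative in $(\theta_k^+,c_{k+1},\theta_{k+1}^-)$ is invertible. The inhomogeneous linearized system therefore reduces to
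$$\delta c_{k+1}=M_k\,\delta c_k+e_k,$$
where $M_k$ is $dB$, $dS$ or the identity.

From one brake move to the next there are boundedly many steps, and the product of the $M_k$ is always the hyperbolic matrix of Lemma 3. So the linearization of $(\Phi_k^0)_{k\in\mathbb Z}$ is invertible on $\ell^\infty$, with a uniform bound.

The contraction principle gives existence, uniqueness and convergence. The linearization remains invertible, which gives the last assertion. A pointwise limit of solutions solves the equations of the limiting itinerary, so uniqueness gives continuity. ∎

## 5. Avoiding the Sun

Call a brake move in an itinerary *regular* if the deflections at its two ends have the same sign. This holds when both neighboring moves have directions in $(0,\pi)$. An itinerary is *regular* if all its brake moves are.

A *brake segment* is an orbit segment solving the matching equation of one brake move, with data near the limiting data and $j=0$.

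**Lemma 6.** *For small $\mu>0$, a brake segment is collision-free in each of these cases:*

1. *its two deflections have the same sign;*
2. *it contains an instant at which all velocities vanish.*

*In the first case, the senses of its two passages around the Sun depend only on the move and its two neighbors, and not on $\mu$.*

*Proof.* Let planet 1 be the inner one, and put $r_{ik}=|q_i-q_k|$. Use the Jacobi vectors
$$x=q_1-q_0,\qquad y=q_2-\frac{q_0+\mu q_1}{1+\mu},$$
and put $G=x\wedge\dot x$. Since $J=0$, we have $y\wedge\dot y=O(G)$. Let $I$ be the time interval of the segment with a small fixed time $t_0$ removed at each end.

*Step 1: the middle of the segment.* On $I$,
$$\ddot x=-(1+\mu)x/|x|^3+f,\qquad f=O(\mu|x|),$$
$$\dot G=\mu\,(x\wedge y)\,(r_{12}^{-3}-r_{02}^{-3}). \tag{8}$$
The vector $e=(1+\mu)x/|x|+iG\dot x$ is continuous through regularized collisions and has length near $1$. It satisfies
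$$\dot e=i\dot G\dot x+iGf,\qquad x\wedge e=G\operatorname{Re}(\bar x\dot x).$$
Let $\varphi$ be the small angle from $e$ to $y$. The product $|x||\dot x|$ is bounded, and the last factor in (8) is $O(|x|)$. Consequently
$$|\dot G|\le C\mu(|\varphi|+|G|),\qquad |\dot\varphi|\le C(\mu|\varphi|+|G|).$$

Suppose there is a collision with the Sun at time $t_c$, and put $\varphi_*=\varphi(t_c)$. Since $G(t_c)=0$, Gronwall's inequality gives
$$G=O(\mu\varphi_*),\qquad \varphi=(1+O(\mu))\varphi_*\qquad\text{on } I. \tag{9}$$
We have $\varphi_*\ne0$. Otherwise the motion would be on a fixed line, which is impossible at an encounter with $0<|\delta|<\pi$.

Put $\ell=z\wedge\dot z$. At the ends of $I$, (9) gives
$$\ell=\Big(|y|\tfrac{d}{dt}|x|-|x|\tfrac d{dt}|y|+o(1)\Big)\varphi_*.$$
The bracket is close to $-2$ at the left end and close to $2$ at the right end.

*Step 2: the encounters.* We show that $\ell$ keeps its sign from each end of $I$ to the adjacent closest approach. Put that approach at $t=0$. The constants in this step do not depend on $t_0$.

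Let $\psi$ be the angle from $Q$ to $z$, and let $M=\sup|\ell|$ on the interval in question. Since $J=0$, we have $Q\wedge\dot Q=O(\ell)$. Hence
$$|\dot\psi|\le CM/|z|^2,\qquad |\dot\ell|=\big|(Q\wedge z)(r_{02}^{-3}-r_{01}^{-3})\big|\le C|z|^2|\psi|.$$
By Lemma 4, $|z|\asymp\mu+|t|$. Integrating from the end of $I$ gives
$$|\psi(t)|\le C|\varphi_*|/t_0+CM/(\mu+|t|).$$
So $\ell$ varies by at most $Ct_0^2(|\varphi_*|+M)$. For small $t_0$, and then small $\mu$, it keeps its sign.

At closest approach, $\ell$ has the sign of the deflection. A collision with the Sun therefore forces opposite deflections. This proves case 1.

*Step 3: a rest instant.* Suppose that, in addition to the collision, all velocities vanish at time $t_b$. This time is near the middle of the segment. Between $t_b$ and $t_c$,
$$|G|\le C\mu|\varphi_*||t-t_c|,\qquad |\dot x|\le C|t-t_c|^{-1/3}.$$
The angle between $x$ and $e$ is thus $O(\mu\varphi_*)$. By (9), $x\wedge y$ has the sign of $\varphi_*$ throughout this interval.

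Also $r_{12}<r_{02}$ there, because $x$ is shorter than $y$ and points in nearly the same direction. By (8), $G$ is strictly monotone. This contradicts $G(t_b)=G(t_c)=0$ and proves case 2.

Finally, fix the move and its neighbors. By the implicit function theorem, the brake segments form a continuous family over a connected set of parameters $(\mu,c_k,\theta_k^-,\theta_{k+1}^+)$ with $\mu>0$. In case 1, $G\ne0$ at both pericenters of $x$ throughout the family. Its signs there are therefore constant. ∎

## 6. Massless asteroids

Number the brake moves of an itinerary by $n\in\mathbb Z$. In the limiting motion, the outer planet of the $n$th brake move rests at the *rest point* $(-1)^nR$, at the *rest time* $t_n$. At time $t_n+s$ its radius is
$$r(s)=R-s^2/(2R^2)+O(s^4).$$

A *timetable of scale $L$* consists of integers $n_k$ and *senses* $\epsilon_k\in\{-1,0,1\}$, for $k\in\mathbb Z$, such that
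$$L/2\le n_{k+1}-n_k\le4L,\qquad \epsilon_k\equiv n_{k+1}-n_k \pmod 2,\qquad \epsilon_{k-1}+\epsilon_k\ne0.$$
The asteroid is to *visit* the outer planet near each time $t_{n_k}$. Between visits it follows a long Kepler arc through one apocenter. The arc is radial if $\epsilon_k=0$, and otherwise sweeps the angle $\epsilon_k\pi$.

Define
$$\Omega=\{q:\ |q|-|\operatorname{Im}q|<R\}.$$
Its boundary consists of four parabolic arcs issuing from $\pm R$. The Sun and the planets stay in $\Omega\cup\{\pm R\}$.

**Lemma 7.** *Let $\mu=0$ and let $L$ be large. Every timetable of scale $L$ is followed by a chain of such arcs that preserves the speed relative to the planet at each visit. The visits occur at times $t_{n_k}+s_k$ with $s_k=O(L^{-2/3})$. The asteroid has no other collision with the Sun or the planets. The interiors of its nonradial arcs lie in $\Omega$.*

*For fixed $L$ and small $\mu>0$, the conclusions of Proposition 5 hold for a massless asteroid following any such timetable.*

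*Proof.* Consider an arc of energy $h$ between radii $r,r'$ near $R$. Its angular momentum is $0$ or $\pm\sqrt{2rr'/(r+r')}$. Its radial speeds $v,v'$ at the two ends are positive smooth functions of $(r,r',h)$ near $(R,R,0)$.

Its duration is $T(h)-g(r,r',h)$, where $g$ is the time spent on the omitted part of the ellipse. The function $g$ is also smooth near $(R,R,0)$. The prescribed durations are comparable to $L$, so they determine energies $h_k(s_k,s_{k+1})$ with
$$-h_k\asymp L^{-2/3},\qquad \nabla h_k=O(L^{-5/3}).$$

Equality of the relative speeds at the $k$th visit reads
$$\dot r(s_k)=\frac{h_k-h_{k-1}}{v_k+v'_{k-1}}. \tag{10}$$
The right side is $O(L^{-2/3})$ in $C^1$. The left side vanishes at $0$ and has derivative $-1/R^2$ there. So (10) has a unique small solution in $\ell^\infty$, of size $O(L^{-2/3})$, and its linearization has a uniformly bounded inverse.

The asteroid is in $|q|\le R$ only for a time $o(1)$ around each visit. It then has nonzero velocity relative to the visited planet, and no other body of positive mass is near. So there are no other collisions with these bodies.

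On a nonradial arc, (1) and $r,r'\le R$ give
$$\frac1{|q|}\ge\frac1R-\frac v{|G|}|\sin\vartheta|.$$
Since $R-r$ and $R-r'$ are $O(L^{-4/3})$, we also have
$$\frac{v^2}{G^2}=\frac1{rr'}+\frac{2h}{G^2}<\frac1{R^2}.$$
Thus the interior of the arc lies in $\Omega$.

As $L\to\infty$, the ends of the arcs converge to zero-energy motions along $\partial\Omega$ or the real axis. Measured from the outward radial direction, the limiting velocity directions at the $k$th visit are
$$\theta^-=\pi-\epsilon_{k-1}\pi/4,\qquad \theta^+=\epsilon_k\pi/4. \tag{11}$$
They are not parallel, because $\epsilon_{k-1}+\epsilon_k\ne0$. So Lemma 4 applies to each visit, with $\kappa=\mu$.

The endpoints of each arc are nonconjugate for fixed time. Indeed, a variation fixing both endpoints has $\delta G=0$, by (1) or (2). It then has $\delta h=0$, by the formula for the duration. Since $v\neq0$, the variation vanishes.

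For $\mu>0$, describe each visit by its closest-approach data $(s_k,w_k^-,w_k^+)$, with $|w_k^-|=|w_k^+|$. Measure time and direction from the corresponding apocenter of the planet. Match positions and velocities at an intermediate time of each arc.

Each matching equation involves only a bounded stretch of the planets' orbit. By Lemma 4 and Proposition 5, it converges in $C^1$ to its limit, uniformly in $k$. By nonconjugacy, the linearized limiting system reduces to the linearization of (10), which is invertible. The proof of Proposition 5 now applies. ∎

## 7. Generating the braid group

A *schedule* is an itinerary together with a timetable for each asteroid. Different asteroids will have different scales. A schedule is *clean* if no two asteroids meet in its limiting motion.

Take a clean schedule with regular itinerary. Resolve each collision of its limiting motion by a small arc. Use the sweep (7) at encounters and visits, and a full turn in the sense given by Lemma 6 at the Sun. This gives a path in $\mathcal X_N$, called the *model*. It does not depend on $\mu$.

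We cut schedules into finite blocks at midpoints of moves $S_+$. The *length* of a block is its number of brake moves. We need the following notions.

* An **anchor** is a clean periodic schedule $A^\infty$ with itinerary $(B_0S_+)^\infty$, such that the block $A$ has odd length and all senses are $+1$.
* An **excursion** is a clean schedule $A^\infty wA^\infty$ with regular itinerary. Its limiting motion tends to that of the anchor at both ends. For large $n$, the model of $A^nwA^n$ therefore closes up to a loop. Writing its class as $[A]^n[w][A]^n$ defines $[w]\in\Pi_N$.
* The **turning schedules** $Z^\pm$ are clean and invariant under time reversal about a central brake move. Their itineraries are $\cdots S_\pm B_0S_\pm\,B_0\,S_\mp B_0S_\mp\cdots$. The schedule $Z^+$ agrees with the anchor in the far past, and $Z^-$ agrees with it in the far future.
* A brake move is **marked** by a set $\Lambda$ of bodies if no asteroid visits it and, at its rest time, $\Lambda$ is exactly the set of bodies on the closed outward ray from the rest point.

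**Proposition 8.** *For every $N\ge3$ there are an anchor, two turning schedules and finitely many excursions such that:*

1. *$[A]$ and the classes $[w]$ generate $\Pi_N$;*
2. *each of the sets $\{1\}$, $\{2\}$ and $\{2,i\}$, for $3\le i<N$, marks a move in one of the excursions;*
3. *some brake move of $A$ is not visited.*

### Proof for three bodies

Take $A=B_0S_+$, and allow all junctions except those between $S_-$ and a brake move. Every resulting itinerary is regular.

Form a directed graph with a start vertex and an end vertex for each move. Its edges are the moves and the allowed junctions. It is strongly connected, so finitely many directed closed walks based on the edge $S_+$ generate its fundamental group. Take these as the blocks $w$, together with $B_0S_+$ and $B_\pi S_+$. This choice fixes the bound on consecutive free moves. Properties 2 and 3 are clear.

The model maps the graph to $\mathcal X_3=\mathbb C\setminus\{0,1\}$, with coordinate $\zeta=(q_2-q_0)/(q_1-q_0)$. We must show that it is onto on fundamental groups.

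Take a base point just to the right of $1$. Let $c$ be a small loop around $1$. Let $b$ go out along $(1,\infty)$, around a large circle and back. These two loops generate $\Pi_3$.

The junctions at $p$ form a connected subgraph, which is mapped into a small punctured disc about $1$. Let $\chi_{ik}$ be the sweep from the free direction $\theta_i$ to $\theta_k$. By (7),
$$\chi_{12}-\chi_{32}+\chi_{34}-\chi_{14}=2\pi.$$
So an undirected cycle of this subgraph generates the fundamental group of the punctured disc. The same holds at $\bar p$. The image therefore contains $c$, and arbitrary powers of $c$ may be inserted between moves.

Up to such powers, $S_\pm$ runs around the unit circle and represents $b^{\pm1}$. The move $B_0$ runs along $(1,\infty)$ and circles $\infty$ twice. It therefore represents $b^e$ with $e\in\{-2,0,2\}$. The image contains $b^{e+1}$ and $b^{e-1}$, and hence $b$. ∎

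### The inductive step

Suppose the proposition holds for $N-1$ bodies, which we call *old*. We add an asteroid $X$.

Let $m$ be the length of $A$. Fix an unvisited brake move of $A$, and write $A^*$ for a copy of $A$ in which $X$ visits this move. For a large integer $\nu$, put
$$\hat A=A^\nu A^*A^\nu,\qquad L=(2\nu+1)m.$$
This is the new anchor. In it and in the new excursions, $X$ uses sense $+1$ across odd gaps and sense $0$ across even gaps. The new excursion blocks are of three kinds.

**(i)** The block $A^2$ and, for each old $w$, whichever of $w$ and $wA$ has even length. These contain no visit by $X$.

**(ii)** Three copies of $A^{4\nu+1}$, with visits as indicated:
$$u_1=A^\nu A^*A^{2\nu-1}A\,A^\nu,\qquad u_2=A^\nu A\,A^{2\nu-1}A^*A^\nu,\qquad u_{12}=A^\nu A^*A^{2\nu-1}A^*A^\nu.$$

**(iii)** For each marked move in property 2, the block $A^{\nu'}w^*A^{\nu''}$, in which $X$ visits that move of the old block $w$. We choose $\nu',\nu''\in\{\nu,\nu+1\}$ so that both adjacent gaps are odd.

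To extend a turning schedule, number its central move $0$. On the anchor side, let $X$ follow its periodic timetable as far as a visit at distance $n\in[L,2L)$ from the center. Join $-n$ to $n$ by a radial arc, and extend by symmetry.

For large $\nu$, all of these are timetables of scale $L$.

**Cleanness and the model.** The old bodies follow finitely many fixed motions, and they stay in a disc independent of $\nu$. The asteroid $X$ is in this disc only within a bounded time of its visits. As $\nu\to\infty$, its motion there converges to motion along $\partial\Omega$ or along the real axis.

By Lemma 7 the old bodies lie in $\Omega\cup\mathbb R$. The outward ray from a point of $\partial\Omega\setminus\mathbb R$ misses this set. Near the ends of the radial arcs of $X$, the old bodies follow the anchor or its reversal. They then lie in $\Omega\cup\{\pm R\}$, which misses the real rays beyond $\pm R$.

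Only finitely many limiting situations occur. Hence, for large $\nu$, *the closed outward ray from $X$ contains no old body, except during short intervals around the visits of $X$.* During those intervals only the visited planet is close to $X$. So all the new schedules are clean.

Push $X$ out along this ray to a very large circle. Outside the short intervals, this is a homotopy of the model.

At a visit in the anchor or an excursion, the adjacent senses are $(1,1)$, $(1,0)$ or $(0,1)$. By (11) and (7), the sweep is $-3\pi/2$, $-7\pi/4$ or $-7\pi/4$ respectively. In each case it differs from the short passage outside the planet by one clockwise turn. Thus a visit to a move marked by $\Lambda$ inserts a *simple clockwise loop of $X$ enclosing exactly $\Lambda$*, based on the large circle.

**Generation.** We use standard facts about braid groups [5]. Forgetting $X$ gives a surjection $\Pi_N\to\Pi_{N-1}$. Its kernel is the free group $\mathbb F$ of loops of $X$ among the old bodies.

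Let $\mathcal P\subset\Pi_N$ be the subgroup of motions in which $X$ stays on the large circle. It is an extension of $\Pi_{N-1}$ by the cyclic group generated by the circuit $\partial$ of that circle, and $\Pi_N=\mathbb F\mathcal P$. The group $\mathcal P\cong P_{N-1}$ acts on $\mathbb F$ as the pure mapping class group of the punctured disc. This action is transitive on simple clockwise loops that are based on the boundary and enclose a given set of bodies.

Let $\Gamma$ be generated by $[\hat A]$ and the classes of the new blocks. The blocks (ii) have classes
$$[u_1]=x_1\gamma,\qquad [u_2]=x_2\gamma,\qquad [u_{12}]=x_1x_2\gamma.$$
Here $x_1,x_2$ are the loops inserted by the two visits, transported to the base point. The element $\gamma\in\mathcal P$ is the old motion $A^{4\nu+1}$, with $X$ making half a circuit in the inertial frame. These three identities show that $x_1,x_2,\gamma\in\Gamma$.

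The blocks (i) give elements of $\mathcal P$ in which $X$ keeps its direction in the inertial frame. In particular $\gamma^2=\partial\,[A^2]^{4\nu+1}$, so $\partial\in\Gamma$.

The projection of $\Gamma\cap\mathcal P$ to $\Pi_{N-1}$ contains $[A]^2$ and $[A]^{4\nu+1}$, and hence $[A]$. By (i) it then contains every old $[w]$. So the projection is onto, and $\mathcal P\subset\Gamma$.

Call a set of old bodies *good* if $\Gamma$ contains a simple loop enclosing exactly that set. By transitivity, $\Gamma$ then contains all such loops. If $\Lambda'\subset\Lambda$ are both good, so is $\Lambda\setminus\Lambda'$. Indeed, a simple loop around $\Lambda$ factors into simple loops around the two parts.

By (iii), the sets $\{1\}$, $\{2\}$ and $\{2,i\}$ are good. The set of all old bodies is good because $\partial\in\Gamma$. Hence every singleton is good. It follows that $\mathbb F\subset\Gamma$, and so $\Gamma=\Pi_N$.

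Finally, the old marked moves keep their marks in the blocks (i). The set $\{2,X\}$ marks an unvisited move of the appropriate parity during the radial arc of $u_{12}$. The block $\hat A$ has unvisited moves. This completes the induction. ∎

## 8. Proof of Proposition 1

Fix the finitely many schedules of Proposition 8, and then take $\mu>0$ small. The massless asteroids do not interact. So Proposition 5 and Lemma 7 assign a unique reduced orbit to every schedule with the chosen scales and the chosen bound on free moves. This orbit depends continuously on the schedule.

**The basic orbits are collision-free.** For the anchor and the excursions, this follows from cleanness, Lemma 4 and case 1 of Lemma 6. The same lemmas show that these orbits have the classes of their models.

By uniqueness, the orbit of each turning schedule is invariant under time reversal. At the middle of its central move, therefore, $(q,-\dot q)=e^{i\alpha}(q,\dot q)$ for some $\alpha$. Since $q\neq0$, this forces $\dot q=0$. Case 2 of Lemma 6 applies to the central move, and case 1 applies to all the other brake moves. So these two orbits are collision-free as well.

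Each basic orbit is asymptotic at both ends to the anchor orbit or its reversal. The closure of their union is thus a compact collision-free set.

**The orbit $O$ and its homoclinic orbits.** Start at the center of $Z^-$ and follow it into the anchor. Continue through $2n$ copies of $A$, and then follow $Z^+$ up to its center. Reflect this stretch at both ends to obtain a periodic schedule. Its orbit $O$ is a periodic brake orbit, by uniqueness.

For each excursion block $w$, and also for $w=A$, insert $w$ once in the middle of one stretch $A^{2n}$. By continuous dependence on the schedule, the resulting orbit $O_w$ is homoclinic to $O$.

Fix any window length. For large $n$, every window of that length in these schedules also occurs in a basic schedule. The space of schedules is compact, so the dependence on the schedule is uniformly continuous. Thus, with $\mu$ fixed and $n$ large, $O$ and all the $O_w$ are uniformly close to the basic orbits. In particular they are collision-free.

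Let $\gamma_1\gamma_2$ be the path of $O$ from one rest configuration to the other, split at the insertion point. The class of $O_w$ is
$$\gamma_1[w]\gamma_2\,(\gamma_1\gamma_2)^{-1}=\gamma_1[w]\gamma_1^{-1}.$$
By Proposition 8, these classes generate $\Pi_N$.

**Hyperbolicity and transversality.** Consider a bounded solution of the reduced variational equation along $O$ or $O_w$. By Proposition 5, we may subtract a multiple of the flow direction so that its three-body part vanishes. By Lemma 7, each asteroid part then vanishes too.

So the only bounded solutions are multiples of the flow direction. For $O$, this means that the Poincaré map has no multiplier on the unit circle. For $O_w$, it means that the stable and unstable manifolds of $O$ meet transversally.

**The rotation angle.** The angle $\rho$ depends only on the Sun and the planets. Modulo $2\pi$, it is the sum of the angles between successive encounters of the planets. The itinerary of $O$ contains only brake moves and symmetric moves.

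The matching equations and these angles converge in $C^1$, including in the parameter $j$. The inverses of the linearized systems are uniformly bounded. Hence the $j$-derivative of each angle along the continuation of $O$ differs from its value at $\mu=0$ by $o(1)$, uniformly in $n$.

At $\mu=j=0$ the angles do not depend on the state, so these limiting derivatives are the numbers (6). Both are negative. Since $J=\mu j$, we conclude that $\rho'(0)<0$.

This proves Proposition 1, and with it the Theorem. ∎
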